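\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amscd}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\PP{\mathbb{P}}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}

\begin{document}

\title{Real nodal surfaces and Zolotarev functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every even $d$ we construct a real surface of degree $d$ in $\PP^3$ with $\frac{27}{64}d^3+O(d^2)$ nodes, all of them real, and with no other singularities. Hence the constant $\frac{5}{12}$, obtained by Breske, Labs and van Straten from the surfaces of Chmutov, is not the asymptotic constant for real nodes. The lower bound for the maximal number of real nodes is improved in every even degree $d\geq 14$.

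All the surfaces come from one divisor with $162$ real nodes in the cube of a real elliptic curve.
\end{abstract}

\maketitle
\tableofcontents

A surface in $\PP^3$ is called \emph{nodal} if each of its complex singular points is a node, that is, an ordinary double point. Let $\mu(d)$ be the largest number of nodes on a nodal surface of degree $d$, and let $\mu_\R(d)\leq\mu(d)$ be the largest number of real nodes on a nodal surface of degree $d$ defined over $\R$. This paper concerns the growth of $\mu_\R(d)$.

Miyaoka \cite{Mi} proved that $\mu(d)\leq\frac49d(d-1)^2$ for $d\geq4$. In the other direction Chmutov \cite{Ch} found surfaces with $\frac5{12}d^3+O(d^2)$ nodes, whose coordinates are in general not real. Breske, Labs and van Straten \cite{BLS} took up the long-standing question of how many nodes can be real, and they reached Chmutov's numbers with real nodes only, by means of real line arrangements. Later Escudero \cite{Es} gained a term linear in $d$ when $d$ is divisible by $3$. For even $d$ these constructions give
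\begin{equation}\label{old}
\mu_\R(d)\geq C(d):=\binom d2\frac d2+\Big\lfloor\frac{d^2-3d+3}{3}\Big\rfloor\Big(\frac d2-1\Big)=\frac5{12}d^3+O(d^2).
\end{equation}
Better surfaces with real nodes are known in several degrees $d\leq12$, for instance those of Barth \cite{Ba} and Sarti \cite{Sa}; see \cite{BLS}. To our knowledge the leading coefficient in \eqref{old} has not been improved for real nodes.

Our purpose is to show that this coefficient is not optimal.

\begin{thm}\label{main}
For every $n\geq1$ there is a nodal surface $S_n\subset\PP^3$ of degree $d=2n$, defined over $\R$, with exactly
\[
N(n)=3n^3-3n^2+n+\frac{3n-5}{2}\Big\lfloor\frac{(n-1)^2}{4}\Big\rfloor=\frac{27}{64}d^3-\frac{35}{32}d^2+O(d)
\]
nodes. All these nodes are real.
\end{thm}

\subsection{Construction via an abelian threefold}
Let $\tau=1.839\ldots$ be the real root of the equation $\tau^3=\tau^2+\tau+1$. We put $u=\tau^2+1$ and $c=\tau^2+\tau-1$, and we consider the symmetric polynomial
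\begin{equation}\label{F}
F(x,y,z)=u^2(xy+yz+zx+c)^2-4(u-x^2)(u-y^2)(u-z^2).
\end{equation}
It defines a surface $\Sigma\subset(\PP^1)^3$ of tridegree $(2,2,2)$, which is studied in Section \ref{first}. Let $E$ be the smooth projective real curve of genus one given by
\[
w^2=(x^2-1)(x^2-\tau^2),
\]
and let $\xi\colon E\to\PP^1$ be the double cover $(x,w)\mapsto x$. We denote by $D\subset E^3$ the pullback of $\Sigma$ under $\xi\times\xi\times\xi$. In Section \ref{second} we prove:

\begin{thm}\label{divisor}
The divisor $D\subset E^3$ has exactly $162$ singular points. They are all nodes, and they all lie in $E(\R)^3$.
\end{thm}

Theorem \ref{main} is deduced in Section \ref{third}. There is an isogeny $E_n\to E$ of degree $n$ such that every preimage of a real point is real. We pull $D$ back to $E_n^3$ and divide by the group of order $48$ generated by the permutations and the sign changes of the three coordinates. The quotient of $E_n^3$ is $\PP^3$, and the image of the divisor is a surface of degree $2n$ with about $162n^3/48=\frac{27}{64}(2n)^3$ real nodes.

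\subsection{Relation to the surfaces of Segre and Chmutov}
The method of creating nodes by pulling a surface back under a branched cover goes back to B.~Segre \cite{Se}. He also used surfaces of the form $\ell_1\cdots\ell_d=g^2$ with linear forms $\ell_i$, and the surfaces $S_n$ are of this form (see Remark \ref{segre}). The covers in \cite{Ch} and \cite{BLS} are given by Chebyshev and folding polynomials, so they come from isogenies of algebraic tori. Ours are symmetric powers of rational functions that come from isogenies of elliptic curves. Such maps are familiar in complex dynamics \cite{Ue}, \cite{Du}, and the rational functions we need are those of Zolotarev \cite{Ak}.

We claim no originality for these covers, nor for using them to multiply complex nodes. The contribution of this paper is the control of reality, and above all the divisor of Theorem \ref{divisor}. The proofs of both theorems use only elementary facts about elliptic curves.

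\subsection{Consequences}
The first values in the range $d\geq14$ are as follows.
\[
\begin{array}{c|cccc}
d&14&16&18&20\\ \hline
C(d)&949&1450&2105&2926\\
N(d/2)&961&1466&2129&2960
\end{array}
\]

\begin{cor}\label{compare}
We have $\mu_\R(d)\geq N(d/2)>C(d)$ for every even $d\geq10$, and
\[
\frac5{12}<\frac{27}{64}\leq\limsup_{d\to\infty}\frac{\mu_\R(d)}{d^3}\leq\frac49 .
\]
\end{cor}

A real node is \emph{solitary} if it is an isolated point of the real locus. A real nodal surface of degree $d$ has at most $\frac5{12}d^3+o(d^3)$ solitary nodes \cite{BL}. So, along the even degrees, the maximal numbers of real nodes and of solitary nodes differ already in the leading term.

We do not determine the growth of $\mu_\R(d)$, and our construction gives nothing in odd degrees. We also leave open whether $\mu_\R(d)=\mu(d)$ for all $d$.

\begin{prob}
Does $\mu_\R(d)/d^3$ converge, and if so, what is its limit?
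\end{prob}

\subsection{Notation}\label{notation}
We write $\PP^1=\C\cup\{\infty\}$. The polynomial $F$ is regarded as a form of degree $2$ on each factor of $(\PP^1)^3$. The same convention applies to its coefficients and discriminants, so that our equations have a meaning at $\infty$. A node of a hypersurface, in any dimension, is a singular point at which the Hessian of a local equation is nondegenerate.

The following identities are immediate from the equation of $\tau$:
\begin{equation}\label{id}
u+2\tau=\tau u,\qquad u-2=\frac u\tau,\qquad c+2=\tau^3,\qquad c-2\tau=\frac1\tau .
\end{equation}
We set
\[
\rho=\sqrt u,\qquad s=\frac{u+c}{2\rho}=\frac{\tau(2\tau+1)}{2\rho}.
\]
From $1.83<\tau<1.84$ we get $4<c<u$ and
\begin{equation}\label{order}
0<\tau^{-1}<1<\tau<s<\rho<\tau^2 .
\end{equation}
Here $s<\rho$ is equivalent to $c<u$, and $\tau<s$ is equivalent to $4(\tau^2+1)<(2\tau+1)^2$.

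The branch locus of $\xi$ and the image of the real locus of $E$ are
\[
B=\{\pm1,\pm\tau\},\qquad I=[-1,1]\cup\{x\in\R\mid |x|\geq\tau\}\cup\{\infty\}.
\]
By the equation of $E$ we have $\xi^{-1}(I)=E(\R)$. Finally, for $b\in B$ we define $t_b$ by
\[
t_1=-\tau^{-1},\qquad t_\tau=-\tau^2,\qquad t_{-b}=-t_b .
\]
By \eqref{order}, the nine points $\pm\rho$, $\pm s$, $\infty$ and $t_b$ are distinct and lie in $I\setminus B$.

\section{The first step -- a symmetric surface in $(\PP^1)^3$}\label{first}
In this section we find the singular points of $\Sigma$ and describe how $\Sigma$ meets the loci where one, two or three coordinates belong to $B$. We shall use throughout that $F$ is invariant under permutations of the variables and under $(x,y,z)\mapsto(-x,-y,-z)$.

\subsection{The surface as a double cover}
We start with a standard observation.

\begin{lem}\label{double}
Let $M$ be a complex manifold and let $Z\subset M\times\PP^1$ be given, locally on $M$, by a binary quadratic form $\alpha z^2+2\beta z+\gamma$ with discriminant $\delta=\beta^2-\alpha\gamma$. Let $p\in M$.
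\begin{enumerate}
\item If $Z$ has a singular point over $p$, then $\delta$ vanishes to order at least two at $p$.
\item Assume that $\delta$ vanishes to order two at $p$ with nondegenerate Hessian, and that $\alpha,\beta,\gamma$ do not all vanish at $p$. Then $Z$ has exactly one point over $p$, and this point is a node.
\end{enumerate}
\end{lem}

\begin{proof}
If $\alpha,\beta,\gamma$ all vanish at $p$, then $\delta$ vanishes there to order at least two. Otherwise, after a constant change of coordinate on $\PP^1$, we may assume that $\alpha(p)\neq0$. Over a neighbourhood of $p$ the equation of $Z$ becomes $(\alpha z+\beta)^2=\delta$, and both statements follow.
\end{proof}

Put $R=(u-x^2)(u-y^2)$. Then $F=\alpha z^2+2\beta z+\gamma$, where
\[
\alpha=u^2(x+y)^2+4R,\qquad \beta=u^2(x+y)(xy+c),\qquad \gamma=u^2(xy+c)^2-4uR.
\]
The discriminant is the form of bidegree $(4,4)$
\begin{equation}\label{disc}
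\delta=4uRG,\qquad\text{where}\quad G(x,y)=u^2(x+y)^2-u(xy+c)^2+4R .
\end{equation}
The coefficient of $x^2$ in $G$ is $(u-4)(u-y^2)$.

\begin{lem}\label{fibres}
Let $b\in B$. Then
\begin{equation}\label{Gb}
G(x,b)=(u-4)(u-b^2)(x-t_b)^2 .
\end{equation}
The curve $\Sigma_b=\{F(x,b,z)=0\}\subset\PP^1\times\PP^1$ has exactly one singular point, namely a node at $(t_b,t_b)$.
\end{lem}

\begin{proof}
By symmetry we may assume that $b=1$ or $b=\tau$. The polynomial
\[
F(x,b,x)=u^2(x^2+2bx+c)^2-4(u-b^2)(u-x^2)^2
\]
is a difference of two squares, since $u-1=\tau^2$ and $u-\tau^2=1$. For $b=1$, by \eqref{id}, one of its two factors is
\[
u(x^2+2x+c)-2\tau(u-x^2)=(u+2\tau)x^2+2ux+u(c-2\tau)=\tau u\,(x+\tau^{-1})^2 .
\]
For $b=\tau$ one of the factors is
\[
u(x^2+2\tau x+c)+2(u-x^2)=(u-2)x^2+2u\tau x+u(c+2)=\frac u\tau\,(x+\tau^2)^2 .
\]
In both cases $t_b$ is a multiple root of $F(x,b,x)$. On the diagonal $x=z$ the two partial derivatives of $F(x,b,z)$ are equal, so both vanish at $(t_b,t_b)$. This is therefore a singular point of $\Sigma_b$.

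By Lemma \ref{double}(1), $t_b$ is a multiple root of
\[
\delta(x,b)=4u(u-b^2)(u-x^2)\,G(x,b).
\]
As $t_b\neq\pm\rho$, it is a multiple root of $G(x,b)$. The latter is a quadratic polynomial with leading coefficient $(u-4)(u-b^2)\neq0$, which proves \eqref{Gb}.

Thus the binary quartic $\delta(x,b)$ has the simple roots $\pm\rho$ and the double root $t_b$. Moreover $\beta(t_b,b)\neq0$, because $t_b+b\neq0$ and $t_bb+c$ equals $c-\tau^{-1}=2\tau$ or $c-\tau^3=-2$. We conclude by Lemma \ref{double}.
\end{proof}

\begin{cor}\label{lines}
For all $b,b'\in B$, equal or not, the binary quadratic form $F(b',b,z)$ has two distinct roots.
\end{cor}

\begin{proof}
The roots $\pm\rho$ and $t_b$ of $\delta(x,b)$ do not belong to $B$, so $\delta(b',b)\neq0$.
\end{proof}

\begin{prop}\label{twelve}
The surface $\Sigma$ has exactly $12$ singular points. They are nodes, and they are obtained by permuting the coordinates of
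\[
(\rho,-\rho,\infty),\qquad(\rho,\rho,-s),\qquad(-\rho,-\rho,s).
\]
\end{prop}

\begin{proof}
By \eqref{disc}, the curve $\{\delta=0\}\subset\PP^1\times\PP^1$ is the union of the four lines $x=\pm\rho$, $y=\pm\rho$ and of the curve $\Gamma=\{G=0\}$ of bidegree $(2,2)$. We have
\begin{equation}\label{Grho}
G(\rho,y)=u\big((\rho y+u)^2-(\rho y+c)^2\big)=2u\rho\,(u-c)(y+s).
\end{equation}
As a binary quadratic form, $G(\rho,y)$ has the simple roots $-s$ and $\infty$, and both differ from $\pm\rho$. By symmetry, $\Gamma$ meets each of the four lines transversally in two points that lie on none of the other three.

The discriminant of $G$ with respect to $x$ is a binary quartic in $y$. It vanishes at the four points of $B$ by \eqref{Gb}. It does not vanish at $\rho$, by \eqref{Grho} and the symmetry of $G$. Hence it has four simple roots, and $\Gamma$ is smooth by Lemma \ref{double}(1). It follows that $\{\delta=0\}$ has exactly $4+8=12$ singular points. They are nodes and they lie on the four lines.

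Over the line $x=\rho$ we have
\[
F(\rho,y,z)=u^2\big(yz+\rho(y+z)+c\big)^2 .
\]
The bilinear form in the bracket has determinant $c-u\neq0$. So $\alpha,\beta,\gamma$ have no common zero on this line, nor, by symmetry, on the other three. By Lemma \ref{double}, the singular points of $\Sigma$ are $12$ nodes, one over each node of $\{\delta=0\}$. Those with $x=\rho$ have $y=\rho,\,-s,\,-\rho,\,\infty$, and the bilinear form gives $z=-s,\,\rho,\,\infty,\,-\rho$ respectively. The others are obtained by symmetry.
\end{proof}

\subsection{The points with all coordinates in $B$}

\begin{lem}\label{corners}
The set $\Sigma\cap B^3$ consists of the $18$ points obtained by permuting the coordinates of $\pm(\tau,-\tau,1)$ and $\pm(1,1,-\tau)$.
\end{lem}

\begin{proof}
Let $(x,y,z)\in B^3$ have exactly $k$ coordinates in $\{\pm1\}$, and put $h=xy+yz+zx+c$. Then $F(x,y,z)=u^2h^2-4\tau^{2k}$. By \eqref{id} we have $u(\tau-1)=2\tau$, so the point lies on $\Sigma$ if and only if
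\[
|h|=(\tau-1)\tau^{k-1}.
\]
Up to permutations and a common change of sign there are ten triples. They are listed below, with decimal values rounded.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|lll}
k&(\tau-1)\tau^{k-1}&\multicolumn{3}{c}{\text{triples and the values of }h}\\ \hline
3&2.84&(1,1,1):\ 7.22&(1,1,-1):\ 3.22&\\
2&\tau^2-\tau\approx1.54&(1,1,\tau):\ 8.90&(1,-1,\tau):\ 3.22&(1,1,-\tau):\ \tau^2-\tau\\
1&\tau-1\approx0.84&(\tau,\tau,1):\ 11.28&(\tau,\tau,-1):\ 3.93&(\tau,-\tau,1):\ \tau-1\\
0&0.46&(\tau,\tau,\tau):\ 14.37&(\tau,\tau,-\tau):\ 0.84&
\end{array}
\]
Equality holds exactly for the two triples in the last column. They give $2\cdot3+2\cdot6=18$ points.
\end{proof}

\begin{rem}
The choice of $\tau$ can be explained by a count of parameters, which is not used in the proofs. The surfaces
\[
(\lambda_1(xy+yz+zx)+\lambda_2)^2=(\lambda_3-x^2)(\lambda_3-y^2)(\lambda_3-z^2)
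\]
depend on two parameters, up to a common rescaling of $x,y,z$. For a general one the four branch points of $\Gamma\to\PP^1$ play the role of $B$ in Lemma \ref{fibres}. The two parameters are spent on the two orbits of Lemma \ref{corners}. What matters for us is that the solution is real and satisfies the inequalities \eqref{order}.
\end{rem}

\section{The second step -- a nodal divisor in $E^3$}\label{second}
We now collect the points found in Section \ref{first}.

\begin{defi}\label{special}
An unordered triple of points of $\PP^1$, with repetitions allowed, is \emph{special} if it is one of the following eleven:
\begin{enumerate}
\item[(I)] $\{\rho,-\rho,\infty\}$;
\item[(II)] $\{\rho,\rho,-s\}$ or $\{-\rho,-\rho,s\}$;
\item[(III)] $\{t_b,t_b,b\}$ with $b\in B$;
\item[(IV)] $\{\tau,-\tau,1\}$ or $\{\tau,-\tau,-1\}$;
\item[(V)] $\{1,1,-\tau\}$ or $\{-1,-1,\tau\}$.
\end{enumerate}
\end{defi}

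By Section \ref{notation}, every entry of a special triple lies in $I$.

\begin{prop}\label{singD}
A point $p=(p_1,p_2,p_3)\in E^3$ is a singular point of $D$ if and only if the triple $\{\xi(p_1),\xi(p_2),\xi(p_3)\}$ is special. Every singular point of $D$ is a node.
\end{prop}

\begin{proof}
Let $a_i=\xi(p_i)$ and $a=(a_1,a_2,a_3)$, and let $J=\{i\mid a_i\in B\}$. Choose local coordinates $x_i$ on $\PP^1$ centered at $a_i$ and $v_i$ on $E$ centered at $p_i$, such that $x_i=v_i^2$ for $i\in J$ and $x_i=v_i$ for $i\notin J$. Let $g(x_1,x_2,x_3)$ be a local equation of $\Sigma$, and let $g_i$ and $g_{ij}$ be its partial derivatives at $a$. Up to terms of order three, the equation of $D$ at $p$ is
\[
g(a)+\sum_{i\notin J}g_iv_i+\sum_{i\in J}g_iv_i^2+\frac12\sum_{i,j\notin J}g_{ij}v_iv_j .
\]
So $p$ is a singular point of $D$ if and only if $a\in\Sigma$ and $g_i=0$ for all $i\notin J$. Such a point is a node if and only if $g_i\neq0$ for all $i\in J$ and the matrix $(g_{ij})_{i,j\notin J}$ is invertible. We distinguish four cases.

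If $J$ is empty, then $p$ is singular exactly when $a$ is a singular point of $\Sigma$. By Proposition \ref{twelve} this gives the types (I) and (II), and $p$ is a node.

If $J$ has one element, say $a_2=b\in B$, then $p$ is singular exactly when $(a_1,a_3)$ is a singular point of $\Sigma_b$. By Lemma \ref{fibres} this gives the type (III), and the matrix $(g_{ij})_{i,j\notin J}$ is invertible. No singular point of $\Sigma$ has a coordinate in $B$, so $g_2\neq0$. Hence $p$ is a node.

If $J$ has two elements and $a\in\Sigma$, then $g_i\neq0$ for the remaining index $i$, by Corollary \ref{lines}. So $D$ is smooth at $p$.

If $J$ has three elements, then $p$ is singular exactly when $a\in\Sigma$. By Lemma \ref{corners} this gives the types (IV) and (V). Corollary \ref{lines}, applied in each of the three directions, shows that $g_1,g_2,g_3$ are all nonzero. Hence $p$ is a node.
\end{proof}

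\begin{proof}[Proof of Theorem \ref{divisor}]
There are $12$ ordered triples of type (I) or (II), and each has $8$ preimages in $E^3$. There are $12$ ordered triples of type (III), each with $4$ preimages, and $18$ of type (IV) or (V), each with one preimage. By Proposition \ref{singD}, the singular locus of $D$ consists of $96+48+18=162$ nodes. They are real, because the entries of the special triples lie in $I$ and $\xi^{-1}(I)=E(\R)$.
\end{proof}

\section{The third step -- descent to $\PP^3$}\label{third}

\subsection{Zolotarev functions}
We take the point $\xi^{-1}(\tau)$ as the origin of $E$. Then $\xi$ is an even function whose ramification points are the $2$-torsion points. As $E(\R)$ has two connected components, we can write
\[
E=\C/(\Z+i\theta\Z),\qquad\theta>0,
\]
with the real structure induced by complex conjugation. The real locus is the image of the two lines $\R$ and $\R+i\theta/2$.

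The function $\xi$ is even and real, so it takes real values on the segment $[0,i\theta/2]$. The interior of this segment does not meet $E(\R)$, and is therefore mapped into
\[
\PP^1(\R)\setminus I=(-\tau,-1)\cup(1,\tau).
\]
Since $\xi(0)=\tau$, it is mapped into $(1,\tau)$. The value $\xi(i\theta/2)$ is a branch point different from $\tau$, so $\xi(i\theta/2)=1$.

For $n\geq1$ let
\[
E_n=\C/(n\Z+i\theta\Z),
\]
again with the real structure given by conjugation. Let $\phi_n\colon E_n\to E$ be the isogeny of degree $n$ induced by the identity of $\C$. We denote by $\xi_n\colon E_n\to\PP^1$ the Weierstrass function of $E_n$, which is real, and by $B_n\subset\PP^1$ its four branch points. As $\xi\circ\phi_n$ is even and real, there is a real rational function $f_n$ of degree $n$ with
\[
\xi\circ\phi_n=f_n\circ\xi_n .
\]
Up to real M\"obius transformations, $f_n$ is a Zolotarev function. We need the following properties.

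\begin{lem}\label{zolo}
Let $m=\lfloor(n-1)/2\rfloor$ and $m'=\lfloor n/2\rfloor$.
\begin{enumerate}
\item The set $f_n^{-1}(I)$ is contained in $\PP^1(\R)$.
\item If $a\notin B$, then $f_n^{-1}(a)$ consists of $n$ points, none of them in $B_n$.
\item The set $f_n^{-1}(b)\setminus B_n$ has $m$ elements for $b=1,\tau$, and $m'$ elements for $b=-1,-\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
The real loci of $E$ and of $E_n$ have the same preimage in $\C$, namely the set of numbers with imaginary part in $\frac\theta2\Z$. Hence
\[
(\xi\circ\phi_n)^{-1}(I)=\phi_n^{-1}(E(\R))=E_n(\R).
\]
So $f_n^{-1}(I)=\xi_n(E_n(\R))$, which proves (1).

If $a\notin B$, then $(\xi\circ\phi_n)^{-1}(a)$ consists of $2n$ points. None of them is a $2$-torsion point, and $\xi_n$ identifies them in pairs. This proves (2).

If $b\in B$, then $(\xi\circ\phi_n)^{-1}(b)$ consists of $n$ points. If $\epsilon_b$ of them are $2$-torsion points, then $f_n^{-1}(b)\setminus B_n$ has $(n-\epsilon_b)/2$ elements. For odd $n$ the isogeny $\phi_n$ is bijective on $2$-torsion points, so $\epsilon_b=1$ for all $b$. For even $n$ it maps the $2$-torsion points $0$ and $n/2$ to $0$, and the other two to $i\theta/2$. In this case $\epsilon_\tau=\epsilon_1=2$ and $\epsilon_{-\tau}=\epsilon_{-1}=0$. This proves (3).
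\end{proof}

\subsection{The construction}
We identify $\PP^3$ with the space of binary cubic forms up to scale, that is, with the space of unordered triples of points of $\PP^1$. Let $\sigma\colon(\PP^1)^3\to\PP^3$ be the quotient map. By the theorem on symmetric functions, every real symmetric form of tridegree $(k,k,k)$ is the pullback under $\sigma$ of a real form of degree $k$.

After clearing denominators, $F(f_n(q_1),f_n(q_2),f_n(q_3))$ is a nonzero real symmetric form of tridegree $(2n,2n,2n)$ in $(q_1,q_2,q_3)\in(\PP^1)^3$. We write it as $\sigma^*\Phi_n$, and we define the real surface of degree $2n$
\[
S_n=\{\Phi_n=0\}\subset\PP^3 .
\]
The surface $S_1$ is a quadric cone. The maps fit into the following commutative diagram, whose bottom arrow is the symmetric cube of $f_n$:
\[
\begin{CD}
E_n^3 @>{\phi_n\times\phi_n\times\phi_n}>> E^3\\
@V{\xi_n\times\xi_n\times\xi_n}VV @VV{\xi\times\xi\times\xi}V\\
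(\PP^1)^3 @>{f_n\times f_n\times f_n}>> (\PP^1)^3\\
@V{\sigma}VV @VV{\sigma}V\\
\PP^3 @>>> \PP^3 .
\end{CD}
\]
Let $\pi\colon E_n^3\to\PP^3$ be the composition of the two maps on the left. It is surjective. Its differential at $(p_1,p_2,p_3)$ is invertible exactly when the three points $\xi_n(p_i)$ are distinct and lie outside $B_n$.

\begin{prop}\label{singS}
The singular points of $S_n$ are the triples $\{q_1,q_2,q_3\}$ of distinct points of $\PP^1\setminus B_n$ such that $\{f_n(q_1),f_n(q_2),f_n(q_3)\}$ is special. Each of them is a node and is real.
\end{prop}

\begin{proof}
By construction, the divisor $D_n=\pi^*S_n$ is the pullback of $D$ under the \'etale map $E_n^3\to E^3$. By Proposition \ref{singD}, its singular points are the points lying over special triples, and all of them are nodes.

Let $q$ be a singular point of $S_n$, with local equation $\Phi$, and choose $p\in\pi^{-1}(q)$. Since $\Phi$ and $d\Phi$ vanish at $q$, the point $p$ is singular on $D_n$, and in local coordinates
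\[
\operatorname{Hess}_p(\Phi\circ\pi)=(d\pi_p)^{T}\cdot\operatorname{Hess}_q(\Phi)\cdot d\pi_p .
\]
The left hand side is invertible, because $p$ is a node. So $d\pi_p$ and $\operatorname{Hess}_q(\Phi)$ are both invertible. It follows that $q$ is a node and is a triple as in the statement.

Conversely, let $q$ be such a triple and let $p\in\pi^{-1}(q)$. Then $p$ is a singular point of $D_n$ and $\pi$ is a local isomorphism at $p$. Hence $S_n$ is singular at $q$.

Finally, the entries of a special triple lie in $I$. By Lemma \ref{zolo}(1) the points $q_1,q_2,q_3$ are real, and so is the binary cubic that has them as its roots.
\end{proof}

It remains to count these triples.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{singS}, $S_n$ is a nodal surface of degree $2n$ all of whose nodes are real. We count the nodes according to the type of their special triple, using Lemma \ref{zolo} and the relation $m+m'=n-1$:
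\[
\renewcommand{\arraystretch}{1.45}
\begin{array}{c|l}
\text{type}&\text{number of nodes}\\ \hline
\text{(I)}&n^3\\
\text{(II)}&2n\binom n2=n^2(n-1)\\
\text{(III)}&(2m+2m')\binom n2=n(n-1)^2\\
\text{(IV)}&mm'(m+m')=mm'(n-1)\\
\text{(V)}&\binom m2m'+\binom{m'}2m=\frac12mm'(n-3)
\end{array}
\]
The sum is $3n^3-3n^2+n+\frac12mm'(3n-5)$. Since $mm'=\lfloor(n-1)^2/4\rfloor$, this is $N(n)$. Explicitly,
\begin{equation}\label{explicit}
N(n)=\begin{cases}
\frac18(27n^3-35n^2+18n)&\text{if $n$ is even,}\\[2pt]
\frac18(27n^3-35n^2+21n-5)&\text{if $n$ is odd,}
\end{cases}
\end{equation}
and the substitution $n=d/2$ gives the asymptotic formula.
\end{proof}

\begin{proof}[Proof of Corollary \ref{compare}]
By \eqref{old} we have $C(2n)\leq\frac13(10n^3-13n^2+9n-3)$. Together with \eqref{explicit} this gives, for $n\geq2$,
\[
N(n)-C(2n)\geq\frac{n^3-n^2-18n+24}{24},
\]
and the right hand side is positive for $n\geq5$. The bounds for the upper limit follow from Theorem \ref{main} and from Miyaoka's inequality $\mu(d)\leq\frac49d(d-1)^2$.
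\end{proof}

\begin{rem}\label{segre}
For $q\in\PP^1$ let $\ell_q$ be the linear form on $\PP^3$ that evaluates a binary cubic at $q$. By \eqref{F}, the equation of $S_n$ can be written as
\[
\kappa\prod_{q\in f_n^{-1}(\{\rho,-\rho\})}\ell_q=g^2,
\]
where $g$ is a real form of degree $n$ and $\kappa$ is a real constant. The nodes of types (I) and (II) are the $\frac14d^2(d-1)$ points $\ell_q=\ell_{q'}=g=0$, which are present on a general surface of this form \cite{Se}. The types (III), (IV) and (V) add to the leading coefficient $\frac14$ the amounts $\frac18$, $\frac1{32}$ and $\frac1{64}$ respectively. All three are needed in order to exceed $\frac5{12}$.
\end{rem}

\end{document}
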